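# The Gross–Kohnen–Zagier theorem for Abel–Jacobi images of Heegner cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every weight $2k\ge4$, the complex and $\ell$-adic Abel–Jacobi images of Heegner cycles are the coefficients of a cusp form of weight $k+\frac12$. This holds for modular curves and for Shimura curves over $\mathbb Q$. In particular, the components belonging to a newform lie on one line, at positions given by the associated Jacobi form. In the complex case the torsion ambiguity is bounded independently of the discriminant, which gives the relations conjectured by Hopkins.

## 1. Introduction

Gross, Kohnen and Zagier [GKZ] proved that the components of Heegner points belonging to a weight 2 newform lie on a line, at positions given by the coefficients of a Jacobi form. Borcherds [B] and Yuan–Zhang–Zhang [YZZ] generalized this to special cycles on orthogonal Shimura varieties.

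In weight $2k>2$, Heegner points are replaced by Heegner cycles of codimension $k$ on Kuga–Sato varieties. The analogous theorem has been expected since [GKZ, Ch. V]. The best results I know are the following. (I could not search the literature, and all references are from memory.)

* S. Zhang [Zh] and Xue [X] computed height pairings of Heegner cycles. Deducing linear relations from these requires nondegeneracy of the height pairing, which is open.
* Zemel [Ze] proved modularity in a formal quotient, whose relations are defined by singular theta lifts.
* Hopkins [Ho] conjectured the theorem for explicit complex Abel–Jacobi integrals and tested it numerically.
* Longo and Nicole [LN] obtained related results in ordinary $p$-adic families.
* Funke and Millson [FM] proved modularity in cohomology with coefficients. Applied to Heegner cycles this says nothing, since they are homologically trivial.

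We prove the theorem unconditionally for the complex Abel–Jacobi map and for every $\ell$-adic one. We do not prove it in the Chow group itself, and we do not prove that the generator of the line is nonzero when $L'(f,k)\neq0$.

**Method.** The key idea comes from Schwagenscheidt [S]. Along a closed geodesic, a lattice of signature $(1,2)$ splits into a binary and a unary part. The first gives Hecke's weight one theta series, and the second gives a mock modular form with rational coefficients. He uses their Rankin–Cohen bracket to evaluate cycle integrals of meromorphic modular forms.

We show that closed geodesics give real coordinates on the intermediate Jacobian. Up to rational numbers of bounded denominator, the *holomorphic projection* of the same bracket is the generating series of one coordinate of the Heegner cycles.

For the $\ell$-adic theorem we split a larger lattice along the curve itself, following the embedding trick of Borcherds and [YZZ].

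## 2. Statements

Fix $k\ge2$, and put $\nu=k-1$ and $\kappa=k+\frac12$. Let $V_{\mathbb R}$ be the space of real polynomials $x(z)=az^2+bz+c$, with the quadratic form $Q(x)=ac-b^2/4$ and bilinear form $(x,x)=2Q(x)$. The group $\mathrm{PSL}_2(\mathbb R)$ acts on polynomials of degree at most $2i$ by $(\gamma P)(\gamma z)=\gamma'(z)^iP(z)$.

Let $L\subset V_{\mathbb R}$ be an even lattice. Every even lattice of signature $(1,2)$ arises in this way. Let $L^\vee$ be its dual, $\rho_L$ its Weil representation, and $V=L\otimes\mathbb Q$. Let $\Gamma$ have finite index in the subgroup of $\mathrm{PSL}_2(\mathbb R)$ preserving every coset of $L$ in $L^\vee$.

Let $W=\mathbb R[z]_{\le2\nu}$. This is the quotient of $\mathrm{Sym}^\nu V_{\mathbb R}$ by the multiples of the tensor dual to $Q$. Hence the products of $\nu$ elements of $L^\vee$ span a $\Gamma$-stable lattice $W_{\mathbb Z}\subset W$.

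If $Q(x)>0$, let $z_x\in\mathbb H$ be the root of $x$, and let $\operatorname{sgn}x$ be the sign of its leading coefficient. For $m>0$ and $\mu\in L^\vee/L$, put $L_{m,\mu}=\{x\in\mu+L:Q(x)=m\}$. The **Heegner cycle** is
$$Z(m,\mu)=\sum_{x\in\Gamma\backslash L_{m,\mu}}\frac1{|\Gamma_x|}\,[z_x]\otimes x^\nu .$$

### The complex Abel–Jacobi map

Put
$$C_0=(\mathrm{Div}(\mathbb H)\otimes W_{\mathbb Z})_\Gamma,\qquad C_1=(\mathrm{Div}^0(\mathbb H)\otimes W_{\mathbb Z})_\Gamma,$$
with the natural map $\partial:C_1\to C_0$. Let $S=S_{2k}(\Gamma)$, with complex dual $S^\vee$. Integration defines
$$C_1\to S^\vee,\qquad ([z]-[w])\otimes P\mapsto\Big(F\mapsto\int_w^zF(u)P(u)\,du\Big).$$
The kernel of $\partial$ is the image of $H_1(\Gamma,W_{\mathbb Z})$. By Eichler–Shimura, it maps onto a full lattice $\Pi\subset S^\vee$. Put $J=S^\vee/\Pi$.

The cokernel $(W_{\mathbb Z})_\Gamma$ of $\partial$ is finite. Fix $e\ge1$ such that each $e/|\Gamma_x|$ is an integer annihilating it. Define $y(m,\mu)\in J$ as the image of any $c\in C_1$ with $\partial c=eZ(m,\mu)$.

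**Theorem A.** *Let $g_1,\dots,g_s$ be a basis of $S_\kappa(\rho_L)$ with integer coefficients $c_i(m,\mu)$. There are an integer $t\ge1$ and points $u_1,\dots,u_s\in J$ such that*
$$t\,y(m,\mu)=\sum_i c_i(m,\mu)\,u_i\qquad\text{for all }m,\mu .$$
*In particular, the $y(m,\mu)$ generate a finitely generated group of rank at most $\dim S_\kappa(\rho_L)$.*

### The $\ell$-adic Abel–Jacobi map

Here assume $\Gamma=\mathrm{SO}(V)(\mathbb Q)^+\cap U$, where $U\subset \mathrm{SO}(V)(\mathbb A_f)$ is compact open and preserves the cosets of $L$ in $L^\vee$.

If $U$ is neat, then $\mathcal X=\Gamma\backslash\mathbb H$ has a canonical model over a number field, and $W_{\mathbb Q}$ defines a lisse $\mathbb Q_\ell$-sheaf $\mathcal W$ on it. The cycle $Z(m,\mu)$ has a Gysin class $y_\ell(m,\mu)$ in
$$H_\ell=\varinjlim_K H^2(\mathcal X_K,\mathcal W(1))=\varinjlim_K H^1\big(K,H^1(\mathcal X_{\overline{\mathbb Q}},\mathcal W(1))\big).$$
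Here $K$ runs over number fields and cohomology is continuous [J]. The equality holds because the geometric $H^0$ and $H^2$ vanish. The analogous group formed with parabolic cohomology injects into $H_\ell$, because the boundary quotient is a sum of copies of $\mathbb Q_\ell(-\nu)$.

Pullback to smaller $U$ is injective and preserves these classes. For general $U$ we pass to a neat normal subgroup and take invariants.

**Theorem B.** *For every prime $\ell$,*
$$\sum_{m,\mu}y_\ell(m,\mu)\,q^m\mathfrak e_\mu\in S_\kappa(\rho_L)_{\mathbb Q}\otimes_{\mathbb Q}H_\ell .$$

These are the usual Abel–Jacobi classes, described on the base curve. Up to a fixed factor, $x^\nu$ is the class of the CM cycle in the Kuga–Sato fibre over $z_x$, and $J$ is isogenous to the part of the intermediate Jacobian belonging to $S$. See [BDLP] and [N]. The proofs use only the definitions above.

### Newforms

For $\Gamma_0(N)$ take
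$$L=N^{-1/2}\{Naz^2+2Nbz+c\},\qquad L^\vee=N^{-1/2}\{Naz^2+bz+c\},$$
with $a,b,c\in\mathbb Z$. Index the cycles by the discriminant $D=-4Nm$ and by $\mu\in\mathbb Z/2N$. Then $S_\kappa(\rho_L)$ is the space of Jacobi cusp forms of weight $k+1$ and index $N$.

Let $f\in S_{2k}(\Gamma_0(N))$ be a newform whose $L$-function has sign $-1$, and let $E$ be its coefficient field. Let $\phi_f$ be the corresponding Jacobi form [SZ], with coefficients $c_f(D,\mu)$ in the integers of $E$.

**Corollary C.**

1. *In each of $J\otimes\mathbb Q$ and $H_\ell$ there is an element $y_f$ of the $f$-component such that, for all $D,\mu$, the $f$-component of the class of $Z(D,\mu)$ is $c_f(D,\mu)\,y_f$.*

2. *(Hopkins' relations.) Suppose $E=\mathbb Q$. Let $\Pi_f\subset\mathbb C$ be the lattice generated by the integrals of $fP\,dz$ between cusps, for $P\in\mathbb Z[z]_{\le2\nu}$. Put*
$$Y_f(D,\mu)=\sum_x\frac6{|\Gamma_x|}\int_{i\infty}^{z_x}f(z)\,x(z)^{k-1}dz\in\mathbb C/\Pi_f,$$
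*where $x$ runs over the classes of positive definite $Naz^2+bz+c$ of discriminant $D$ with $b\equiv\mu\pmod{2N}$. There are $t\ge1$ and $Y\in\mathbb C/\Pi_f$ such that $t\,Y_f(D,\mu)=c_f(D,\mu)\,Y$ for all $D,\mu$.*

3. *If $D$ is fundamental and prime to $N$, and $L(f\otimes\chi_D,k)=0$, then the $f$-component of the class of $Z(D,\mu)$ vanishes in $J\otimes\mathbb Q$ and in every $H_\ell$.*

## 3. Results quoted for Theorem A

Write $q=e^{2\pi i\tau}$ and $X=4\pi\operatorname{Im}\tau$. Call a family of numbers **boundedly rational** if it lies in $\frac1t\mathbb Z$ for a single $t\geq 1$.

**(F1)** (McGraw [Mc].) The spaces $M_w(\rho_L)$ and $S_w(\rho_L)$ have bases with integer coefficients.

For $w>2$, Poincaré and Eisenstein series realize every principal part and constant term compatible with the action of translations and of the centre. If these data are rational, they are realized by a weakly holomorphic form with boundedly rational coefficients. To see this, apply McGraw's theorem after multiplying by a power of $\Delta$.

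**(F2)** (Hecke [He]; see [S, §3].) Let $L_1$ be an anisotropic even lattice of signature $(1,1)$. Let $\Gamma_1\subset \mathrm{SO}^+(L_1)$ be infinite and act trivially on $L_1^\vee/L_1$. Let $\operatorname{sgn}=\pm1$ distinguish the two positive cones. Then
$$\vartheta=\sum_{x\in\Gamma_1\backslash L_1^\vee,\ Q(x)>0}\operatorname{sgn}(x)\,q^{Q(x)}\mathfrak e_x$$
is a cusp form of weight 1 for $\rho_{L_1}$.

**(F3)** (Li–Schwagenscheidt [LS, Theorem 1.1].) Let $L_2=(\mathbb Z,-Mu^2)$. Parametrize $L_2^\vee$ by $r\in\frac1{2\sqrt M}\mathbb Z$, so that $Q=-r^2$. Put
$$\beta_0(r,X)=\operatorname{sgn}(r)\operatorname{erfc}(|r|\sqrt X),\qquad \beta_1(r,X)=|r|\operatorname{erfc}(|r|\sqrt X)-\frac{e^{-r^2X}}{\sqrt{\pi X}}.$$
For $\epsilon\in\{0,1\}$ there is a harmonic Maass form $\Theta=\Theta^++\Theta^-$ of weight $\frac12+\epsilon$ for $\rho_{L_2}$ such that
$$\Theta^-=M^{\epsilon/2}\sum_r\beta_\epsilon(r,X)\,q^{-r^2}\mathfrak e_r,$$
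and $\Theta^+$ is a $q$-series with finite principal part and boundedly rational coefficients. In this normalization $\xi\Theta$ is $-M^{-1/2}\sum_{u\in\mathbb Z} u\,q^{u^2/4M}\mathfrak e_u$ for $\epsilon=0$, and $\frac{\sqrt M}{4\pi}\sum_{u\in\mathbb Z} q^{u^2/4M}\mathfrak e_u$ for $\epsilon=1$.

**(F4)** (Sturm's holomorphic projection.) Let $\sum a(m,\mu;X)q^m\mathfrak e_\mu$ be smooth, modular of weight $\kappa>2$ for $\rho_L$, and exponentially decreasing as $X\to\infty$. Then the numbers
$$\frac{m^{\kappa-1}}{\Gamma(\kappa-1)}\int_0^\infty a(m,\mu;X)\,e^{-mX}X^{\kappa-2}\,dX\qquad(m>0)$$
are the coefficients of an element of $S_\kappa(\rho_L)$.

## 4. Closed geodesics give coordinates on $J$

Call $A\in L$ *admissible* if $Q(A)<0$ and its stabilizer $\Gamma_A$ is infinite. Then $\Gamma_A=\langle\gamma_A\rangle$ is cyclic and acts cocompactly on the geodesic $C_A$ joining the roots of $A$. Also, $A^\perp\subset V$ is anisotropic. Put
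$$\delta=\sqrt{-4Q(A)},\qquad F_A(z)=\frac{\delta^{2\nu+1}}\pi\sum_{B\in\Gamma A}B(z)^{-k}.$$
This hyperbolic Poincaré series converges locally uniformly and lies in $S$. For $F\in S$, unfolding gives
$$\langle F,F_A\rangle=c_A\int_{z_0}^{\gamma_Az_0}FA^\nu\,dz\tag{1}$$
with a constant $c_A\in\mathbb R^\times$ (see [K]).

The next lemma is essentially due to Katok [K] and Goldman–Millson [GM].

**Lemma 1.** *The $F_A$ span $S$ over $\mathbb R$.*

*Proof.* Suppose $\operatorname{Re}\langle F,F_A\rangle=0$ for all admissible $A$. On the preimage of $\Gamma$ in $\mathrm{SL}_2(\mathbb R)$, consider the $W^*$-valued cocycle
$$u_\gamma(P)=\operatorname{Re}\int_{z_0}^{\gamma z_0}FP\,dz.$$
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $A_\gamma=cz^2+(d-a)z-b$. If $\gamma$ is hyperbolic, then $A_\gamma$ is a real multiple of an admissible vector, so $u_\gamma(A_\gamma^\nu)=0$ by (1). Otherwise $(\operatorname{tr}\gamma)^2\in\{0,\dots,4\}$, since $(\operatorname{tr}\gamma)^2-1$ is the trace of $\gamma$ on $L$.

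Thus the nonzero polynomial function
$$(u,\gamma)\mapsto u(A_\gamma^\nu)\prod_{i=0}^4\big((\operatorname{tr}\gamma)^2-i\big)$$
on $W_{\mathbb C}^*\rtimes\mathrm{SL}_2(\mathbb C)$ vanishes on the subgroup $\{(u_\gamma,\gamma)\}$. The Zariski closure $\mathcal G$ of that subgroup is therefore proper. It surjects onto $\mathrm{SL}_2$ by Borel density.

It follows that $\mathcal G\cap W_{\mathbb C}^*$ is a proper subrepresentation, hence zero. So $u$ extends to an algebraic cocycle of $\mathrm{SL}_2$, which is a coboundary by complete reducibility. Eichler–Shimura gives $F=0$. ∎

Fix an admissible $A$. For $B\in\Gamma A$ and $P\in W$, the real rational differential $PB^{-k}dz$ has poles only at the endpoints of $C_B$. These endpoints cut $\mathbb P^1(\mathbb R)$ into two arcs. Choose a point $\xi^\pm$ in each arc and set
$$\psi_B^\pm(z,P)=\frac{\delta^{2\nu+1}}\pi\operatorname{Im}\int_{\xi^\pm}^zP(u)B(u)^{-k}\,du\qquad(z\in\mathbb H).$$
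This does not depend on the choice of $\xi^\pm$ within its arc.

Let $\psi_B(z,P)$ be the branch whose arc lies on the same side of $C_B$ as $z$. On $C_B$, take the mean of the two branches. Define
$$\Psi_A(z,P)=\sum_{B\in\Gamma A}\psi_B(z,P).$$
This is a version of the locally harmonic Maass form of Bringmann–Kane–Kohnen [BKK]. Löbrich and Schwagenscheidt [LöS] related such forms to cycle integrals of meromorphic modular forms.

**Lemma 2.** *The series converges absolutely and defines a homomorphism $\Psi_A:C_0\to\mathbb R$. The family*
$$\operatorname{Im}\int_cF_A-\Psi_A(\partial c)\qquad(c\in C_1)$$
*is boundedly rational.*

*Proof.* Let $R=\operatorname{dist}(z,C_B)>0$. Integrate along the geodesic ray from $z$ pointing directly away from $C_B$. At the point $u$ at distance $s$ from $z$,
$$|B(u)|/\operatorname{Im}u=\delta\cosh(R+s),\qquad |P(u)|/(\operatorname{Im}u)^\nu\ll_{z,P}e^{\nu s}.$$
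Hence $\psi_B(z,P)\ll e^{-kR}$. Since $\Gamma_A\backslash C_A$ is compact,
$$\#\{B\in\Gamma A:\operatorname{dist}(z,C_B)\le R\}\ll_z e^R.\tag{2}$$
As $k\ge2$, the series converges absolutely. We have $\psi_{\gamma B}(\gamma z,\gamma P)=\psi_B(z,P)$, so $\Psi_A$ descends to $C_0$.

Choose $\sigma\in\mathrm{PSL}_2(\mathbb R)$ with $(\sigma B)(z)=\delta z$. By the residue theorem, $\psi_B^+-\psi_B^-$ is independent of $z$ and equals $\pm\eta_B(P)$, where
$$\eta_B(P)=\delta^\nu\cdot(\text{coefficient of }z^\nu\text{ in }\sigma P).$$
For $x\in V$ write $\sigma x=az^2+2rz+c$. Then $\delta r=-(x,B)$ and $\delta^2ac=\delta^2Q(x)+(x,B)^2$ are rational. So
$$\eta_B(x^\nu)=\sum_i\frac{\nu!}{i!^2(\nu-2i)!}(\delta^2ac)^i(2\delta r)^{\nu-2i}\in\mathbb Q.$$
The powers $x^\nu$ span $W_{\mathbb Q}$, so $\eta_B(W_{\mathbb Z})\subset\frac1t\mathbb Z$ for some $t$. By $\Gamma$-equivariance, one $t$ works for all $B$.

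Now integrate $F_AP$ term by term along a segment from $w$ to $z$ and take imaginary parts. The term $B$ contributes $\psi_B^+(z,P)-\psi_B^+(w,P)$. This equals $\psi_B(z,P)-\psi_B(w,P)$ unless $C_B$ meets the segment. For the finitely many such $B$, the discrepancy lies in $\frac12\eta_B(P)\mathbb Z\subset\frac1{2t}\mathbb Z$. ∎

We next evaluate $\Psi_A$ on Heegner cycles. Put $r(x)=-(x,A)/\delta$. Let $\chi(r)=\operatorname{sgn}r$ if $k$ is odd, with $\operatorname{sgn}0=0$, and let $\chi(r)=1$ if $k$ is even. For $r\ge0$ and $m>0$ define
$$\lambda(r,m)=m^{\nu+1/2}\int_0^\infty\frac{t^\nu\,dt}{((t+r)^2+m)^k}.$$

**Lemma 3.** *We have $\Psi_A(Z(m,\mu))=(-1)^k(4\delta)^\nu\,\Sigma_A(m,\mu)$, where*
$$\Sigma_A(m,\mu)=\frac1\pi\sum_{x\in\Gamma_A\backslash L_{m,\mu}}\operatorname{sgn}(x)\,\chi(r(x))\,\lambda(|r(x)|,m).$$

*Proof.* Unfolding gives
$$\Psi_A(Z(m,\mu))=\sum_{x\in\Gamma_A\backslash L_{m,\mu}}\psi_A(z_x,x^\nu).$$
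We compare the two sums term by term. Both terms are multiplied by $(-1)^\nu$ under $x\mapsto-x$, so assume $\operatorname{sgn}x=1$.

After applying an element of $\mathrm{PSL}_2(\mathbb R)$, we have $A=\delta z$ and $x=(z+r)^2+m$ with $r=r(x)$. If $r\ne0$, integrate vertically from $-r$ to $z_x=-r+i\sqrt m$. This gives
$$\psi_A(z_x,x^\nu)=\frac{\delta^\nu}\pi(-\operatorname{sgn}r)^k\cdot\frac12\int_{-\sqrt m}^{\sqrt m}\frac{(m-s^2)^\nu}{(|r|+is)^k}\,ds .$$

We claim that the last factor, including the $\frac12$, equals $4^\nu\lambda(|r|,m)$. By homogeneity take $m=1$. For $|r|>1$, the binomial theorem and the beta integral expand both expressions as
$$4^\nu\sum_{h\ge0}(-1)^h\frac{(\nu+h)!\,(\nu+2h)!}{h!\,(2\nu+2h+1)!}\,|r|^{-k-2h}.$$
Both are analytic in $|r|>0$, which proves the claim. The case $r=0$ follows by averaging the two one-sided limits. ∎

## 5. Splitting along the geodesic: proof of Theorem A

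Write $\nu=2j+\epsilon$ with $\epsilon\in\{0,1\}$, and put $\omega=\frac12+\epsilon$, so that $\kappa=1+\omega+2j$. With $\mathcal D=\frac1{2\pi i}\partial_\tau$, the Rankin–Cohen bracket in weights $1$ and $\omega$ is
$$[f,g]=\sum_{s=0}^j(-1)^sb_s\,\mathcal D^{j-s}f\otimes\mathcal D^sg,\qquad b_s=\binom js\binom{\omega+j-1}{j-s}.$$
It sends smooth modular forms of these weights to a smooth modular form of weight $\kappa$. Holomorphic projections of such brackets were studied by Mertens [Me]. We compute the one we need directly.

For $r>0$ put $E_r(X)=e^{r^2X}\beta_\epsilon(r,X)$, and define $E_0$ by continuity. Then $\beta_\epsilon(r,X)=\chi(r)e^{-r^2X}E_{|r|}(X)$ for all real $r$. For $r\ge0$, $m>0$ and $n=m+r^2$, put
$$T(r,m,X)=e^{-nX}\sum_{s=0}^jb_s\,n^{j-s}E_r^{(s)}(X).$$
Since $\mathcal DX=-1$, we have for all real $r$
$$[q^n,\ \beta_\epsilon(r,X)q^{-r^2}]=\chi(r)\,e^{mX}\,T(|r|,m,X)\,q^m.\tag{3}$$

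The next lemma says that projecting (3) produces exactly the function $\lambda$ of Lemma 3.

**Lemma 4.** *There is $c_k\in\mathbb Q^\times$, depending only on $k$, such that*
$$\frac{m^{\kappa-1}}{\Gamma(\kappa-1)}\int_0^\infty T(r,m,X)X^{\kappa-2}dX=\frac{c_k}\pi\lambda(r,m).$$
*Moreover, $\int_0^\infty|T(r,m,X)|X^{\kappa-2}dX\ll_k r^{-k}$ for $r>0$.*

*Proof.* The power series of $e^{z^2}\operatorname{erfc}z$ gives
$$E_r(X)=(-1)^\epsilon\sum_{i\ge0}(-r)^i\frac{X^{\alpha_i}}{\Gamma(\alpha_i+1)},\qquad\alpha_i=\frac{i-\epsilon}2 .$$
We may integrate term by term because $r^2<n$. The function $X^\alpha/\Gamma(\alpha+1)$ contributes to $\int TX^{\kappa-2}dX$ the product of $n^{-\alpha-\omega-j}$ with the left side of the identity
$$\sum_{s=0}^jb_s\frac{\Gamma(\alpha+\omega+2j-s)}{\Gamma(\alpha+1-s)}=\binom{\omega+2j-1}j\frac{\Gamma(\alpha+\omega+j)^2}{\Gamma(\alpha+1)\Gamma(\alpha+\omega)}.\tag{4}$$

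To prove (4), divide by $\Gamma(\alpha+\omega+j)/\Gamma(\alpha+1)$. Both sides become polynomials of degree $j$ in $\alpha$. Their leading coefficients agree by Vandermonde's identity. The right side vanishes at $\alpha=-\omega-h$ for $0\le h<j$. At such a point the left side is a multiple of
$$\sum_s(-1)^s\binom js\frac{\Gamma(\omega+h+s)}{\Gamma(\omega+s)}\cdot\frac{(2j-h-s-1)!}{(j-s)!}.$$
This is the $j$-th difference of a polynomial in $s$ of degree $j-1$, so it vanishes too. This proves (4).

For $\alpha=\alpha_i$ we have $\alpha+\omega+j=(i+k)/2$. The duplication formula gives $\Gamma(\alpha+1)\Gamma(\alpha+\omega)=2^{-i}\sqrt\pi\,i!$. Therefore
$$\int_0^\infty TX^{\kappa-2}dX=\frac{(-1)^\epsilon}{\sqrt\pi}\binom{\nu-\frac12}j\sum_{i\ge0}\frac{(-2r)^i}{i!}\,\Gamma\Big(\frac{i+k}2\Big)^2n^{-(i+k)/2}.$$
Expanding $(t^2+n+2rt)^{-k}$ in powers of $2rt$ shows that the last sum equals
$$2\,\nu!\int_0^\infty t^\nu(t^2+2rt+n)^{-k}\,dt.$$
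This proves the formula, with
$$c_k=(-1)^\epsilon\binom{\nu-\frac12}j\frac{2\,\nu!\sqrt\pi}{\Gamma(\nu+\frac12)}\in\mathbb Q^\times.$$

For the bound, use
$$E_r(X)=\frac{(-r)^\epsilon}\pi\int_0^\infty e^{-r^2Xt}\,\frac{t^{\epsilon-1/2}}{1+t}\,dt.$$
Since $t^\epsilon\le1+t$, this gives $E_r^{(s)}(X)\ll r^{\epsilon-1}X^{-s-1/2}$. As $s\le j<\nu$, the integral in question is $\ll r^{\epsilon-1}n^{j-\nu}\le r^{-k}$. ∎

**Proposition 5.** *For every admissible $A$ there is $G_A\in S_\kappa(\rho_L)$, with real coefficients $c_{G_A}(m,\mu)$, such that the family $\Psi_A(Z(m,\mu))-c_{G_A}(m,\mu)$ is boundedly rational.*

*Proof.* As in [S], put $L_1=L\cap A^\perp$ and $L_2=L\cap\mathbb QA\cong(\mathbb Z,-Mu^2)$. Then $\delta\in\mathbb Q^\times\sqrt M$.

The projection $L^\vee\to L_1^\vee$ is onto, and $\gamma x-x\in L\cap A^\perp$ for $\gamma\in\Gamma_A$ and $x\in L^\vee$. So $\Gamma_A$ acts trivially on $L_1^\vee/L_1$. Take $\vartheta$ from (F2) with $\Gamma_1=\Gamma_A$, and $\Theta$ from (F3) with the coordinate $r=r(x)$. Define
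$$H_\mu=\sum_{\beta\in(\mu+L)/(L_1\oplus L_2)}[\vartheta,\Theta]_\beta .$$
This is the standard trace from $\rho_{L_1\oplus L_2}$ to $\rho_L$ (see [S, §2]), so $H=\sum H_\mu\mathfrak e_\mu$ is modular of weight $\kappa$ for $\rho_L$.

Write $H=H^++H^-$ according to $\Theta=\Theta^++\Theta^-$. The $q$-series $H^+$ has finite principal part and boundedly rational coefficients. The function $H^-$ decreases exponentially as $X\to\infty$, because $\vartheta$ is cuspidal while $\Theta^-$ and its derivatives stay bounded.

By (F1), choose a weakly holomorphic form $h$ of weight $\kappa$, with boundedly rational coefficients, such that $H^+-h$ has only positive exponents. Then (F4) applies to $H-h$ and gives a cusp form $G$.

Decompose $x\in L_{m,\mu}$ as $x_1+x_2$ with $x_i\in L_i^\vee$. For $m>0$ we have $Q(x_1)=m+r(x)^2>0$ and $\operatorname{sgn}x_1=\operatorname{sgn}x$. By (3), the coefficient of $q^m\mathfrak e_\mu$ in $H^-$ is therefore
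$$M^{\epsilon/2}e^{mX}\sum_{x\in\Gamma_A\backslash L_{m,\mu}}\operatorname{sgn}(x)\,\chi(r(x))\,T(|r(x)|,m,X).$$

We have $|r(x)|=\sqrt m\,\sinh\operatorname{dist}(z_x,C_A)$. By (2), only $O_m(1+R)$ terms have $|r(x)|\le R$. The bound in Lemma 4 thus permits termwise integration, and we get
$$c_G(m,\mu)=c_{H^+-h}(m,\mu)+c_kM^{\epsilon/2}\,\Sigma_A(m,\mu).$$
In particular $G$ has real coefficients.

Since $\nu\equiv\epsilon\pmod2$, the number $\delta^\nu M^{-\epsilon/2}$ is rational. By Lemma 3, the form
$$G_A=(-1)^k(4\delta)^\nu c_k^{-1}M^{-\epsilon/2}\,G$$
has the required property. ∎

**Proof of Theorem A.** By Lemma 1, choose admissible $A_1,\dots,A_d$ such that the $F_{A_a}$ form an $\mathbb R$-basis of $S$. The coordinates $u\mapsto\operatorname{Im}u(F_{A_a})$ identify $S^\vee$ with $\mathbb R^d$.

Lemma 2 with $\partial c=0$ shows $\Pi\subset\mathbb Q^d$. As $\Pi$ is a full lattice, it is commensurable with $\mathbb Z^d$.

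Let $\tilde y(m,\mu)\in S^\vee$ be the integral over a chain with boundary $eZ(m,\mu)$. By Lemma 2 and Proposition 5, there is $t_0\geq1$, independent of $m$ and $\mu$, with
$$\tilde y(m,\mu)-e\,\big(c_{G_{A_a}}(m,\mu)\big)_{a}\in\tfrac1{t_0}\mathbb Z^d.$$
Each $G_{A_a}$ is a real linear combination of the $g_i$. So the subtracted vector equals $\sum_ic_i(m,\mu)v_i$ for fixed $v_i\in\mathbb R^d$.

Choose $t$ with $\frac t{t_0}\mathbb Z^d\subset\Pi$, and put $u_i=tv_i\bmod\Pi$. This gives the stated formula. Finite generation follows because $J[t]$ is finite. ∎

## 6. Proof of Theorem B

Let $\Lambda$ be the $E_8$ lattice or the Leech lattice. Put $\hat L=L\oplus\Lambda$, $\hat V=\hat L\otimes\mathbb Q$ and $\hat\kappa=\kappa+\frac12\operatorname{rk}\Lambda$. Then $\rho_{\hat L}=\rho_L$.

Let $\hat W$ be the dual of the space of harmonic polynomials of degree $\nu$ on $\hat V$, and write $v^\nu\in\hat W$ for evaluation at $v$. The same construction for $V$ gives $W_{\mathbb Q}$. A harmonic polynomial on $V$ pulls back to one on $\hat V$. Dually we get an $\mathrm{SO}(V)$-equivariant map
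$$\mathrm{pr}:\hat W\to W_{\mathbb Q},\qquad \mathrm{pr}\big((x+w)^\nu\big)=x^\nu\quad(x\in V,\ w\in\Lambda_{\mathbb Q}).\tag{5}$$

Let $\hat{\mathbb D}\supset\mathbb H$ be the Hermitian domain of negative planes in $\hat V_{\mathbb R}$. Let $\hat\Gamma$ be a neat congruence subgroup preserving the cosets of $\hat L$ in $\hat L^\vee$, and put $\hat{\mathcal X}=\hat\Gamma\backslash\hat{\mathbb D}$.

A vector $v\in\hat V$ with $Q(v)>0$ defines the divisor $\hat{\mathbb D}_v$ of planes orthogonal to $v$. The quotient $\mathcal Y_v=\hat\Gamma_v\backslash\hat{\mathbb D}_v$ carries the flat section $v^\nu$. Put
$$\hat Z(m,\mu)=\sum_{v\in\hat\Gamma\backslash\hat L_{m,\mu}}(\mathcal Y_v,v^\nu).$$
All cycles with $m\le0$ are understood to be zero. We use three known results.

**(F5)** (Funke–Millson [FM], in genus one.) For $\nu\geq1$, the series $\sum_{m>0,\mu}[\hat Z(m,\mu)]q^m\mathfrak e_\mu$ is a holomorphic modular form of weight $\hat\kappa$ for $\rho_{\hat L}$, with values in $H^2(\hat{\mathcal X},\hat W_{\mathbb C})$.

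**(F6)** We have $H^0(\hat\Gamma,\hat W)=H^1(\hat\Gamma,\hat W)=0$. The first follows from Borel density. The second is the vanishing theorem of Raghunathan and Margulis for lattices in simple groups of real rank at least two [Ma, Ch. IX].

**(F7)** (Deligne's canonical models [D].) The varieties $\mathcal X$, $\hat{\mathcal X}$, $\mathcal Y_v$, the natural maps between them, and the $\ell$-adic sheaves attached to algebraic representations are defined over number fields. Equivariant maps of representations give maps of these sheaves. This applies to $\mathrm{pr}$, and to the section $v^\nu$, which is fixed by $\mathrm{SO}(v^\perp)$.

Let $\mathcal A$ be the series in Theorem B, and let $\theta_\Lambda$ be the theta series of $\Lambda$. We claim that
$$\theta_\Lambda\,\mathcal A\in M_{\hat\kappa}(\rho_L)_{\mathbb Q}\otimes H_\ell.\tag{6}$$
Let $(a_{m,\mu})$ be a finite family of rational numbers with $\sum a_{m,\mu}c_g(m,\mu)=0$ for all $g\in M_{\hat\kappa}(\rho_L)$. By (F1) and linear algebra, (6) follows if for every such family
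$$\sum_{m,\mu}a_{m,\mu}\sum_{w\in\Lambda}y_\ell(m-Q(w),\mu)=0.\tag{7}$$

**Step 1: choice of level.** Choose an integer $n\ge3$ with $n^2>4m$ for all $m$ occurring in the family. Take the level subgroup acting trivially on $\hat L^\vee/n\hat L$. Shrink $U$ so that there is a map $\iota:\mathcal X\to\hat{\mathcal X}$. This is harmless because pullback is injective on $H_\ell$.

Let $v\in\hat L_{m,\mu}$ for one of these $m$, let $v'\in\hat\Gamma v$, and suppose that $\hat{\mathbb D}_v$ meets $\hat{\mathbb D}_{v'}$. Then $v$ and $v'$ lie in a positive definite subspace, so $0\le Q(v-v')\le4m$. Also $Q(v-v')\in n^2\mathbb Z$. Hence $v=v'$. So each $\mathcal Y_v$ that occurs is a smooth embedded divisor.

**Step 2: the relation on $\hat{\mathcal X}$.** By (F5) and the comparison theorem, $\sum a_{m,\mu}\hat Z(m,\mu)$ has class zero in $H^2(\hat{\mathcal X}_{\overline{\mathbb Q}},\hat{\mathcal W}(1))$.

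Let $K$ be a number field over which the finitely many objects involved are defined. By (F6) and the Hochschild–Serre spectral sequence [J], the map
$$H^2(\hat{\mathcal X}_K,\hat{\mathcal W}(1))\to H^2(\hat{\mathcal X}_{\overline{\mathbb Q}},\hat{\mathcal W}(1))$$
is injective. So the class already vanishes over $K$.

**Step 3: restriction to $\mathcal X$.** For $v=x+w$, the equation of $\hat{\mathbb D}_v$ restricts on $\mathbb H$ to $x(z)=0$. The intersection is therefore all of $\mathbb H$ if $x=0$, the reduced point $z_x$ if $Q(x)>0$, and empty otherwise. There are two cases for an orbit $\hat\Gamma v$.

* *The orbit contains some $w\in\Lambda$.* Then $\iota$ factors through $\mathcal Y_v$. By the self-intersection formula, the class pulls back to the product of $w^\nu$ with the first Chern class of the normal bundle. By (5), $\mathrm{pr}$ kills it. By Step 1, this orbit contains no vector $x+w'$ with $Q(x)>0$.
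* *The orbit does not meet $\Lambda$.* Then $\iota$ is transverse to $\mathcal Y_v$. The pullback is the class of $\sum[z_x]\otimes(x+w)^\nu$, summed over the $\Gamma$-classes of vectors $x+w\in\hat\Gamma v$ with $Q(x)>0$.

Summing over the orbits and using (5), we obtain
$$\mathrm{pr}\,\iota^*[\hat Z(m,\mu)]=\sum_{w\in\Lambda}y_\ell(m-Q(w),\mu).$$
With Step 2 this proves (7), and hence (6).

**Step 4: division.** Apply any $\mathbb Q$-linear functional $H_\ell\to\mathbb Q$ to $\mathcal A$, obtaining a formal series $g$. By (6), both $E_4\,g$ and $(E_4^3-720\Delta)\,g$ are holomorphic modular forms. The two factors have constant term 1 and no common zero in $\mathbb H$. So $g$ is a holomorphic modular form of weight $\kappa$, and it is cuspidal because it has no constant term. Since $S_\kappa(\rho_L)$ is finite-dimensional, Theorem B follows. ∎

## 7. Proof of Corollary C

**(1)** Let $p\nmid2N$ be prime. The correspondence $T_p$ sends $[z_x]\otimes x^\nu$ to $\sum[z_{x'}]\otimes x'^\nu$, where $x'$ runs over the restrictions of the binary form $x$ to the $p+1$ sublattices of index $p$.

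A form $x'$ of discriminant $p^2D$ is integral on $1$, $1+\left(\frac Dp\right)$ or $p+1$ superlattices of index $p$, according as $p\nmid x'$, $p\,\|\,x'$ or $p^2\mid x'$. Since $(px)^\nu=p^{k-1}x^\nu$, we get
$$T_pZ(D,\mu)=Z(p^2D,p\mu)+p^{k-1}\Big(\frac Dp\Big)Z(D,\mu)+p^{2k-1}Z(D/p^2,p^{-1}\mu).$$
This is also the formula for $T_p$ on the coefficients of Jacobi forms of weight $k+1$.

The $\mathbb Q$-algebra generated by these $T_p$ on $S$ is a product of fields, one of which is $E$. Let $\mathcal H$ be the corresponding component of $J\otimes\mathbb Q$, or of the parabolic part of $H_\ell$. It is an $E$-vector space.

By Theorem A or B, the $f$-component of the generating series lies in $S_\kappa(\rho_L)_E\otimes_E\mathcal H$. The Abel–Jacobi maps commute with correspondences, so this component is killed by every $(T_p-a_p(f))\otimes1$.

By Skoruppa–Zagier [SZ], the Jacobi cusp forms embed Hecke-equivariantly in $S_{2k}(\Gamma_0(N))$, with image containing the newforms of sign $-1$. By strong multiplicity one, the common kernel of the $T_p-a_p(f)$ is $E\phi_f$. Hence the $f$-component of the series is $\phi_f\otimes y_f$ for some $y_f\in\mathcal H$.

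**(2)** Take $e$ divisible by 6. The map $u\mapsto N^{\nu/2}u(f)$ induces $J\to\mathbb C/\Pi_f$. Separating positive and negative definite forms, we see that it sends $y(D,\mu)$ to
$$\tfrac e6\big(Y_f(D,\mu)+(-1)^\nu Y_f(D,-\mu)\big).$$
The Fricke involution exchanges $\mu$ and $-\mu$. Its eigenvalue on $f$ is $(-1)^\nu$, because the sign of $f$ is $-1$. So the image of $y(D,\mu)$ is $\frac e3Y_f(D,\mu)$.

By Theorem A, the $Y_f(D,\mu)$ therefore generate a finitely generated group $\mathcal M$. By (1), there are $t_1\ge1$ and $Y'\in\mathcal M$ such that every $t_1Y_f(D,\mu)-c_f(D,\mu)Y'$ is torsion. Multiplying by the order of the torsion subgroup of $\mathcal M$ gives the claim.

**(3)** By [GKZ, §II.4], for such $D$ the number $|c_f(D,\mu)|^2$ is a nonzero multiple of $L(f\otimes\chi_D,k)$. Now apply (1). ∎

## References

* [B] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions*, Duke Math. J. 97 (1999).
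* [BDLP] M. Bertolini, H. Darmon, D. Lilienfeldt, K. Prasanna, *Generalised Heegner cycles and the complex Abel–Jacobi map*, Math. Z. 298 (2021).
* [BKK] K. Bringmann, B. Kane, W. Kohnen, *Locally harmonic Maass forms and the kernel of the Shintani lift*, IMRN (2015).
* [D] P. Deligne, *Travaux de Shimura*, Sém. Bourbaki 389 (1971).
* [FM] J. Funke, J. Millson, *Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms*, Amer. J. Math. 128 (2006).
* [GKZ] B. Gross, W. Kohnen, D. Zagier, *Heegner points and derivatives of L-series II*, Math. Ann. 278 (1987).
* [GM] W. Goldman, J. Millson, *Eichler–Shimura homology and the finite generation of cusp forms by hyperbolic Poincaré series*, Duke Math. J. 53 (1986).
* [He] E. Hecke, *Zur Theorie der elliptischen Modulfunktionen*, Math. Ann. 97 (1927).
* [Ho] K. Hopkins, *Higher-weight Heegner points*, Experiment. Math. 19 (2010).
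* [J] U. Jannsen, *Continuous étale cohomology*, Math. Ann. 280 (1988).
* [K] S. Katok, *Closed geodesics, periods and arithmetic of modular forms*, Invent. Math. 80 (1985).
* [LN] M. Longo, M.-H. Nicole, *The p-adic variation of the Gross–Kohnen–Zagier theorem*, Forum Math. 31 (2019).
* [LöS] S. Löbrich, M. Schwagenscheidt, *Meromorphic modular forms with rational cycle integrals*, IMRN (2022).
* [LS] Y. Li, M. Schwagenscheidt, *Mock modular forms with integral Fourier coefficients*, Adv. Math. 399 (2022).
* [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer (1991).
* [Mc] W. McGraw, *The rationality of vector valued modular forms associated with the Weil representation*, Math. Ann. 326 (2003).
* [Me] M. Mertens, *Eichler–Selberg type identities for mixed mock modular forms*, Adv. Math. 301 (2016).
* [N] J. Nekovář, *On the p-adic height of Heegner cycles*, Math. Ann. 302 (1995).
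* [S] M. Schwagenscheidt, *Cycle integrals of meromorphic modular forms and Siegel theta functions*, arXiv (2023).
* [SZ] N.-P. Skoruppa, D. Zagier, *Jacobi forms and a certain space of modular forms*, Invent. Math. 94 (1988).
* [X] H. Xue, *Gross–Kohnen–Zagier theorem for higher weight forms*, Math. Res. Lett. 17 (2010).
* [YZZ] X. Yuan, S. Zhang, W. Zhang, *The Gross–Kohnen–Zagier theorem over totally real fields*, Compos. Math. 145 (2009).
* [Ze] S. Zemel, *A Gross–Kohnen–Zagier type theorem for higher-codimensional Heegner cycles*, Res. Number Theory 1 (2015).
* [Zh] S. Zhang, *Heights of Heegner cycles and derivatives of L-series*, Invent. Math. 130 (1997).
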